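\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{cor*}{Corollary}

\theoremstyle{definition}
\newtheorem{thml}{Theorem}
\renewcommand{\thethml}{\Alph{thml}}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\An}{\mathrm{An}}

\begin{document}

\title[Critical points of the metric entropy]{Rigidity of critical points of the metric entropy in fixed conformal classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed surface of genus $\geqslant 2$. By a theorem of Katok, constant curvature maximizes the entropy of the geodesic flow with respect to the Liouville measure among negatively curved metrics of a given area. We prove that this entropy has no other critical point. The result holds for all metrics with Anosov geodesic flow, with no assumption on the sign or the pinching of the curvature, and it is enough to vary the metric in its conformal class. It follows from a formula which determines the squared norm of the differential of the entropy, up to a factor $4/3$, in terms of the entropy itself and of the Godbillon--Vey invariant. In particular, we obtain a differential form of Katok's conformal inequality. We also show that our lower bound is optimal.
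\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented surface of genus $\geqslant 2$, and fix $A>0$. For a smooth Riemannian metric $g$ on $M$, we write $h_\mu(g)$ for its metric entropy, i.e., the entropy of its geodesic flow with respect to the Liouville measure. If $\sigma$ has constant curvature and total area $A$, then $h_\mu(\sigma)$ is equal to
\[
 h_A:=\left(\frac{2\pi|\chi(M)|}{A}\right)^{\frac12}.
\]
A basic problem is to understand the function $h_\mu$ on the metrics of total area $A$, and on each of their conformal classes. Its maximum and its range are known. In this article, we determine its critical points.

The starting point is Katok's inequality \cite{K82}: every negatively curved metric $g=e^{2u}\sigma$ of total area $A$ satisfies
\begin{equation}\label{eq_Katok}
 h_\mu(g)\leqslant h_A\int_M e^u\,\frac{dv_\sigma}{A}.
\end{equation}
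So $h_\mu(g)<h_A$ unless $g=\sigma$. Erchenko and Katok \cite{EK} showed that all the values in $(0,h_A]$ are attained. Barthelm\'e and Erchenko conjectured in \cite{BE1}, and proved in \cite{BE2}, that arbitrarily small values already occur in each conformal class.

These results leave room for other local maxima, for local minima, and for saddle points. The corresponding question for the topological entropy was settled by Katok, Knieper and Weiss \cite{KKW}: the only negatively curved critical points are the metrics of constant curvature. Manning \cite{Man} then proved that the topological entropy decreases along the normalized Ricci flow, and asked whether the metric entropy increases. The metric entropy is known to depend smoothly on the metric \cite{KW,Con}, but its derivative involves derivatives of the Anosov splitting, and is harder to control. Butt, Erchenko, Humbert and Mitsutani \cite{BEHM} recently found a formula for this derivative, and answered Manning's question for $1/6$-pinched metrics. (See also \cite{BEH} for the variations of the harmonic entropy and of the linear drift.) As far as we know, the $1/6$-pinched metrics form the largest class in which critical points of non-constant curvature have been ruled out in the literature.

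We call a metric \emph{Anosov} if its geodesic flow is Anosov. We let $[\sigma]_A^{\An}$ (resp. $[\sigma]_A^{<}$) be the family of smooth Anosov (resp. negatively curved) metrics of total area $A$ that are conformally equivalent to $\sigma$. The first family contains the second one. Anosov metrics can have regions of positive curvature and focal points \cite{Gul}, and some are induced by embeddings in $\R^3$ \cite{DP}. Our first result is the following.

\begin{thml}[Corollary \ref{cor_critical}]\label{thmintro_critical}
Let $\sigma$ be a metric of constant curvature and total area $A$ on $M$. Then $\sigma$ is the only critical point of $h_\mu$ in $[\sigma]_A^{\An}$. In particular, every critical point of $h_\mu$ among the Anosov metrics of total area $A$ has constant curvature.
\end{thml}

We deduce this from an estimate of the differential of $h_\mu$. To state it, let $g$ be Anosov, let $X$, $H$, $V$ be the geodesic, horizontal and vertical vector fields on its unit tangent bundle $SM$, and let $\|\cdot\|$ be the $L^2$-norm for the Liouville probability measure. Let $r\colon SM\to\R$ be the unstable solution of the Riccati equation, i.e., the geodesic curvature of the unstable horocycles. A tangent vector to $[\sigma]_A^{\An}$ at $g$ is a variation $\dot g=2\rho g$, where $\rho\in C^\infty(M)$ has zero mean. We give it the length
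\begin{equation}\label{eq_norm}
 \|\rho\|_g=\left(\|\rho\|^2+\|I_\rho\|^2\right)^{\frac12},
\end{equation}
where $I_\rho$ is the unique continuous solution of $XI_\rho+rI_\rho=H\rho$. The \emph{slope} of the entropy at $g$ is
\[
 |dh_\mu|_g=\sup\left\{dh_\mu(\rho)\;\middle|\;\rho\in C^\infty(M),\ \int_M\rho\,dv_g=0,\ \|\rho\|_g\leqslant 1\right\}.
\]
Since $\|\rho\|\leqslant\|\rho\|_g$, a lower bound on the slope is also a lower bound on the $L^2$-norm of the gradient.

\begin{thml}[Theorem \ref{thm_slope}]\label{thmintro_slope}
Every Anosov metric $g$ on $M$ of total area $A$ satisfies
\[
 h_A^2-h_\mu(g)^2+3\|Vr\|^2\;\leqslant\;|dh_\mu|_g^2\;\leqslant\;h_A^2-h_\mu(g)^2+4\|Vr\|^2 .
\]
\end{thml}

The left-hand side is positive unless the curvature is constant. It also has a meaning in terms of foliations. By Mitsumatsu's formula \cite{Mit,HK}, the Godbillon--Vey invariant $GV(g)$ of the weak unstable foliation has absolute value $2\pi A\,(h_A^2+3\|Vr\|^2)$. So Theorem \ref{thmintro_slope} gives
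\[
 \frac{|GV(g)|}{2\pi A}-h_\mu(g)^2\;\leqslant\;|dh_\mu|_g^2\;\leqslant\;\frac43\left(\frac{|GV(g)|}{2\pi A}-h_\mu(g)^2\right).
\]

Theorem \ref{thmintro_slope} can be seen as a differential form of \eqref{eq_Katok}. Indeed, the map $e^{2u}\sigma\mapsto e^u$ sends $[\sigma]_A^{\An}$ into the unit sphere of $L^2(M,v_\sigma/A)$, and the round metric of that sphere gives the length $\|\rho\|$ to the tangent vector $\rho$. Set
\[
 \Theta(g)=\arccos\frac{h_\mu(g)}{h_A}.
\]
Inequality \eqref{eq_Katok} says that $\Theta(g)$ is at least the spherical distance from $g$ to $\sigma$. We obtain that the gradient of $\Theta$ has norm at least $1$ at every point other than $\sigma$.

\begin{cor*}[Corollary \ref{cor_flexible}]
For every $g\in[\sigma]_A^{\An}$ different from $\sigma$, there exists a smooth function $\rho$ of zero mean such that $d\Theta(\rho)<-\|\rho\|$. In particular, every value close enough to $h_\mu(g)$ is the metric entropy of a small conformal perturbation of $g$ of total area $A$.
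\end{cor*}

Thus the metric entropy is locally flexible in a conformal class at every Anosov metric of non-constant curvature. We also get that negatively curved metrics of small slope are close to $\sigma$ (Corollary \ref{cor_stability}). Our last result is that the lower bound cannot be improved.

\begin{thml}[Propositions \ref{prop_sharp_three} and \ref{prop_sharp_one}]\label{thmintro_sharp}
In Theorem \ref{thmintro_slope}, the constant $3$ is optimal in every conformal class. Moreover, the infimum of $|dh_\mu|_g^2/(h_A^2-h_\mu(g)^2)$ over the metrics on $M$ of total area $A$ and non-constant negative curvature is equal to $1$.
\end{thml}

The picture is different in higher dimension, where a hyperbolic metric need not even be a local maximum of the metric entropy \cite{Fla}.

We do not use the Ricci flow. The direction in which the entropy increases is obtained by an orthogonal projection in a Hilbert space. The formula for the derivative that we start from (Proposition \ref{prop_derivative}) is, in negative curvature, the one of \cite[Theorem D]{BEHM} up to time reversal. We give a different and short proof, which applies to all Anosov metrics. We then use the Pestov identity, which goes back to \cite{GK}. Combining it with the Riccati equation is a standard tool on Anosov surfaces \cite{SU,PSU14}, as is the differentiation of the Riccati equation along the fibers \cite{HK,Pat}. The new step is Proposition \ref{prop_distance}, in which these identities and Wirtinger's inequality in the fibers bound the derivative of the entropy from below.

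Our method is local in the space of metrics. It does not settle Manning's question, and it does not produce an entropy-increasing path that goes all the way to $\sigma$. Theorem \ref{thmintro_critical} removes the local obstructions to the existence of such a path, which suggests the following.

\begin{conj}
Every $g\in[\sigma]_A^{<}$ can be joined to $\sigma$ by a path in $[\sigma]_A^{<}$ along which $h_\mu$ increases.
\end{conj}

Our notations are as follows. All metrics are $C^\infty$ and all functions are real valued. The Gaussian curvature of $g$ is $K$, its area measure is $v_g$, and $\Delta=\mathrm{div}\,\mathrm{grad}$. The geodesic flow is $\Phi_t$, the Liouville probability measure is $\mu$, and $\la\cdot,\cdot\ra$ is the inner product of $L^2=L^2(SM,\mu)$. Functions on $M$ are identified with their lifts to $SM$. We write $\pi_0f$ for the average of $f$ over the fibers of $SM$, and $f^\circ=f-\pi_0f$. When the metric is fixed, we abbreviate $h_\mu(g)$ to $h$.

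\section{Variation of the metric entropy in a fixed conformal class}\label{sec_variation}

In this section, we compute the derivative of $h_\mu$ at an Anosov metric $g$ of total area $A$.

\subsection{The Riccati equation}

The vector fields $X,H,V$ preserve $\mu$ and satisfy
\begin{equation}\label{eq_commutators}
 [V,X]=H,\qquad [H,V]=X,\qquad [X,H]=KV
\end{equation}
(see, for instance, \cite{PSU23}). For $\rho\in C^\infty(M)$, we have $V\rho=0$, $VH\rho=-X\rho$ and $\Delta\rho=X^2\rho+H^2\rho$. The flip $\iota(x,v)=(x,-v)$ preserves $\mu$ and $V$, and changes the signs of $X$ and $H$.

We will use three classical facts. First, the unstable and stable bundles are spanned by vector fields $H+rV$ and $H+sV$, where $r$ and $s$ solve the Riccati equation
\begin{equation}\label{eq_Riccati}
 Xr+r^2+K=0,\qquad Xs+s^2+K=0,
\end{equation}
and satisfy $r>s$ and $r\circ\iota=-s$ (see \cite{Kl,Eb}). Second, the functions $r$ and $s$ are $C^1$ \cite{HK}. Third, Pesin's formula \cite{Pes} gives $h=\int r\,d\mu$.

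Integrating \eqref{eq_Riccati} and using the Gauss--Bonnet theorem, we get $\|r\|^2=h_A^2$. Hence
\begin{equation}\label{eq_variance}
 \|r-h\|^2=h_A^2-h^2 .
\end{equation}
Set $w=1/(r-s)$. It is a positive $C^1$ function, with $w\circ\iota=w$, and \eqref{eq_Riccati} gives
\begin{equation}\label{eq_w}
 Xw=(r+s)w=2rw-1.
\end{equation}

Let $\cD=\{\psi\in L^2\mid X\psi\in L^2\}$, where the derivative is taken in the sense of distributions. Smooth functions are dense in $\cD$ for the graph norm (see Lemma \ref{lem_smoothing}), and $X$ is skew-adjoint on $\cD$. We consider the operator $T=X+r$ and its adjoint $T^*=-X+r$, both with domain $\cD$.

\begin{lem}\label{lem_T}
The operators $T,T^*\colon\cD\to L^2$ are bijective, and their inverses are bounded on $L^2$ and preserve continuous functions. Moreover, for all $\psi\in\cD$,
\begin{equation}\label{eq_index_form}
 \|T^*\psi\|^2=\|X\psi\|^2-\int K\psi^2\,d\mu.
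\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq_w}, we have $2r=1/w+X\log w$. So there exist $C,c>0$ such that $\exp(-\int_0^tr\circ\Phi_{\pm\tau}\,d\tau)\leqslant Ce^{-ct}$ for all $t\geqslant0$. Therefore, the operators
\[
 f\longmapsto\int_0^\infty\exp\left(-\int_0^t r\circ\Phi_{\mp\tau}\,d\tau\right)f\circ\Phi_{\mp t}\,dt
\]
are bounded on $L^2$ and on $C^0(SM)$. They are right inverses of $T$ and $T^*$, respectively. Since each of $T$, $T^*$ is the adjoint of a surjective operator, both are injective. Finally, $-2\la X\psi,r\psi\ra=\int (Xr)\psi^2\,d\mu$, so \eqref{eq_index_form} follows from \eqref{eq_Riccati}.
\end{proof}

In particular, the function $I_\rho=T^{-1}H\rho$ in \eqref{eq_norm} is well defined and continuous.

Write $E=H+rV$. Suppose that both $f$ and $Xf$ are $C^1$. Then \eqref{eq_commutators} and \eqref{eq_Riccati} give, in the sense of distributions,
\begin{equation}\label{eq_commute_C1}
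 X(Vf)=V(Xf)-Hf,\qquad X(Ef)=E(Xf)-r\,Ef.
\end{equation}
So $Vf$ and $Ef$ belong to $\cD$. This applies to $f=r$ and to $f=w$. For $f=r$, we obtain
\begin{equation}\label{eq_Vr}
 T(Vr)=-Er,\qquad (X+3r)(Er)=-HK.
\end{equation}

\begin{lem}\label{lem_Y}
The continuous function $Y=Ew+2w\,Vr$ belongs to $\cD$ and satisfies
\[
 T^*Y=2Vr\qquad\text{and}\qquad\pi_0Y=0.
\]
\end{lem}

\begin{proof}
By \eqref{eq_w} and \eqref{eq_commute_C1}, we have $X(Ew)=2w\,Er+r\,Ew$, that is, $T^*(Ew)=-2w\,Er$. By \eqref{eq_w} and \eqref{eq_Vr},
\[
 T^*(w\,Vr)=Vr-w\,T(Vr)=Vr+w\,Er.
\]
This gives the first equality. Next, $Y=Hw+rVw+2wVr$, so $Y\circ\iota=-Hw-sVw-2wVs$. Therefore,
\[
 Y+Y\circ\iota=(r-s)Vw+2w\,V(r-s)=V\log(r-s).
\]
The right-hand side has zero average on each fiber, and $\pi_0(Y\circ\iota)=\pi_0Y$. Hence $\pi_0Y=0$.
\end{proof}

\subsection{The derivative of the metric entropy}

\begin{prop}\label{prop_derivative}
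Let $g$ be an Anosov metric, and let $g_\eps=e^{2u_\eps}g$ be a smooth family of metrics of the same total area, with $u_0=0$. Set $\rho=\partial_\eps u_\eps|_{\eps=0}$. Then $\eps\mapsto h_\mu(g_\eps)$ is differentiable at $0$, and its derivative is
\[
 dh_\mu(\rho)=\la r,\rho\ra-\la Y,H\rho\ra=\la r-h,\rho\ra-2\la Vr,I_\rho\ra.
\]
\end{prop}

\begin{proof}
Write $u=u_\eps$, and identify the unit tangent bundle of $g_\eps$ with $SM$ by rescaling the vectors. The geodesic vector field, the curvature and the Liouville measure of $g_\eps$ become
\[
 X_\eps=e^{-u}\left(X+(Hu)V\right),\qquad K_\eps=e^{-2u}(K-\Delta u),\qquad d\mu_\eps=e^{2u}d\mu.
\]
For small $\eps$, the metric $g_\eps$ is Anosov. Since the Anosov splitting depends continuously on the vector field, the associated functions $r_\eps$, $s_\eps$, $w_\eps$ converge uniformly to $r$, $s$, $w$ as $\eps\to0$.

The function $\widetilde r=e^{-u}r$ is an approximate solution of the Riccati equation of $g_\eps$. Indeed,
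\[
 R_\eps:=X_\eps\widetilde r+\widetilde r^{\,2}+K_\eps=e^{-2u}\left(Hu\,Vr-r\,Xu-\Delta u\right)=O(\eps)
\]
uniformly on $SM$. The difference $d=r_\eps-\widetilde r$ satisfies $X_\eps d+(r_\eps+\widetilde r)d=-R_\eps$. Using \eqref{eq_w} for $g_\eps$, we get
\begin{equation}\label{eq_difference}
 X_\eps(w_\eps d)+(\widetilde r-s_\eps)\,w_\eps d=-w_\eps R_\eps.
\end{equation}
For small $\eps$, the coefficient $\widetilde r-s_\eps$ is bounded below by a positive constant. Evaluating \eqref{eq_difference} at the points where $w_\eps d$ is extremal, we obtain that $d=O(\eps)$ uniformly. Now $(\widetilde r-s_\eps)w_\eps=1-w_\eps d$, so the integral of \eqref{eq_difference} reads
\[
 \int d\;d\mu_\eps=-\int w_\eps R_\eps\,d\mu_\eps+O(\eps^2).
\]
Since $h_\mu(g_\eps)=\int e^ur\,d\mu+\int d\;d\mu_\eps$, the derivative exists and is equal to
\begin{equation}\label{eq_raw_derivative}
 \la r,\rho\ra+\int w\left(\Delta\rho+r\,X\rho-Vr\,H\rho\right)d\mu.
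\end{equation}

We have $E(H\rho)=H^2\rho-rX\rho$, and thus $\Delta\rho+rX\rho=(X+2r)X\rho+E(H\rho)$. By \eqref{eq_w},
\[
 \int w\,(X+2r)X\rho\,d\mu=\int(2rw-Xw)X\rho\,d\mu=\int X\rho\,d\mu=0.
\]
Another integration by parts gives $\int w\,E(H\rho)\,d\mu=-\la Ew+w\,Vr,H\rho\ra$. So \eqref{eq_raw_derivative} is equal to $\la r,\rho\ra-\la Y,H\rho\ra$. Finally, $\rho$ has zero mean because the area is constant, and $\la Y,H\rho\ra=\la T^*Y,I_\rho\ra=2\la Vr,I_\rho\ra$ by Lemma \ref{lem_Y}.
\end{proof}

Conversely, every $\rho\in C^\infty(M)$ of zero mean comes from such a family, namely $c_\eps e^{2\eps\rho}g$, where the constant $c_\eps$ normalizes the area.

\section{Bounds on the slope of the metric entropy}\label{sec_bounds}

In this section, we prove Theorems \ref{thmintro_critical} and \ref{thmintro_slope}. Let us first explain the idea. Since $\pi_0Y=0$, we can write $Y=V\varphi$. Pretend that $\varphi$ is smooth, and set $G=r+X\varphi$. Then Proposition \ref{prop_derivative} becomes $dh_\mu(\rho)=\la G,\rho\ra$, so the $L^2$-gradient of the entropy is $\pi_0G-h$. The identities of Lemma \ref{lem_identities} below show that
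\[
 \|G\|^2-\|VG\|^2=\|r\|^2+3\|Vr\|^2,
\]
and, by Wirtinger's inequality in the fibers, the left-hand side is at most $\|\pi_0G\|^2$. So $\pi_0G$ cannot be the constant $h$ unless $r$ is. In general, $\varphi$ is not regular enough for this computation. We will carry it out in a dual form, which also gives the bound for the stronger norm \eqref{eq_norm}.

\subsection{Integral identities}

For functions $f_1,f_2$ such that $f_i,Vf_i\in L^2$, we set
\[
 N(f_1,f_2)=\la Vf_1,Vf_2\ra-\la f_1^\circ,f_2^\circ\ra.
\]
Expanding in Fourier series in the fibers, we have $N(f,f)=\sum_{n\neq0}(n^2-1)\|f_n\|^2$. So the symmetric bilinear form $N$ is nonnegative.

\begin{lem}\label{lem_identities}
For every $\varphi\in C^\infty(SM)$, we have
\begin{align}
 \pi_0X\varphi&=\pi_0HV\varphi,\label{eq_id_zero}\\
 N(X\varphi,X\varphi)&=\|\pi_0X\varphi\|^2+\|T^*V\varphi\|^2,\label{eq_id_Pestov}\\
 N(r,X\varphi)&=\la\pi_0r,\pi_0X\varphi\ra-2\la Vr,T^*V\varphi\ra.\label{eq_id_cross}
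\end{align}
\end{lem}

\begin{proof}
Equation \eqref{eq_id_zero} follows from $X=HV-VH$ and $\pi_0V=0$.

The Pestov identity (see, for instance, \cite{PSU23}) states that
\[
 \|VX\varphi\|^2-\|X\varphi\|^2=\|XV\varphi\|^2-\int K(V\varphi)^2\,d\mu.
\]
By \eqref{eq_index_form}, it can be written as
\begin{equation}\label{eq_Pestov}
 \|VX\varphi\|^2=\|X\varphi\|^2+\|T^*V\varphi\|^2,
\end{equation}
which is \eqref{eq_id_Pestov}.

To prove \eqref{eq_id_cross}, we use \eqref{eq_commutators} and integrate by parts:
\begin{align*}
 \la Vr,VX\varphi\ra&=\la Vr,XV\varphi\ra+\la Vr,H\varphi\ra=-\la XVr,V\varphi\ra+\la Vr,H\varphi\ra,\\
 \la r,X\varphi\ra&=\la r,HV\varphi-VH\varphi\ra=-\la Hr,V\varphi\ra+\la Vr,H\varphi\ra.
\end{align*}
By \eqref{eq_Vr}, we have $Hr=-XVr-2rVr$. Therefore,
\[
 \la Vr,VX\varphi\ra-\la r,X\varphi\ra=\la Hr-XVr,V\varphi\ra=-2\la T(Vr),V\varphi\ra=-2\la Vr,T^*V\varphi\ra.
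\]
The left-hand side is equal to $N(r,X\varphi)-\la\pi_0r,\pi_0X\varphi\ra$.
\end{proof}

To apply these identities to functions of low regularity, we need a smoothing procedure that is compatible with the fibers.

\begin{lem}\label{lem_smoothing}
There exist operators $S_\delta$, for $\delta>0$ small, from distributions on $SM$ to $C^\infty(SM)$, which commute with $V$ and $\pi_0$ and satisfy the following. For every $\psi\in L^2$ and every smooth vector field $P$, we have $S_\delta\psi\to\psi$ and $PS_\delta\psi-S_\delta P\psi\to0$ in $L^2$ as $\delta\to0$.

In particular, if $\psi\in\cD$, then $T^*S_\delta\psi\to T^*\psi$ in $L^2$. If $\psi\in L^2$ and the distribution $\pi_0H\psi$ belongs to $L^2$, then $\pi_0HS_\delta\psi\to\pi_0H\psi$ in $L^2$.
\end{lem}

\begin{proof}
Cover $M$ by finitely many charts $U_i$, and choose trivializations $SM|_{U_i}\simeq U_i\times\R/2\pi\mathbb Z$ in which $V=\partial_\theta$. Let $(\chi_i)$ be a partition of unity on $M$ subordinate to this cover. Let $J_\delta^i$ be the convolution with a standard mollifier of width $\delta$ in the coordinates $(x,\theta)$, and set $S_\delta\psi=\sum_iJ_\delta^i(\chi_i\psi)$. This operator commutes with the rotations of the fibers, and so with $V$ and $\pi_0$. Moreover,
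\[
 PS_\delta\psi-S_\delta P\psi=\sum_i[P,J_\delta^i](\chi_i\psi)+\sum_iJ_\delta^i\left((P\chi_i)\psi\right).
\]
The first sum tends to $0$ in $L^2$ by Friedrichs' commutator lemma \cite{Fr}, and the second one tends to $\sum_i(P\chi_i)\psi=0$. The last two claims follow by taking $P=X$ and $P=H$. For the second one, we write
\[
 \pi_0HS_\delta\psi=S_\delta\pi_0H\psi+\pi_0(HS_\delta-S_\delta H)\psi.\qedhere
\]
\end{proof}

\subsection{Distance to the conformal directions}

In the Hilbert space $L^2\oplus L^2$, consider the closed subspace
\[
 \Gamma=\overline{\left\{(\rho,I_\rho)\;\middle|\;\rho\in C^\infty(M),\ \textstyle\int_M\rho\,dv_g=0\right\}}
\]
and the vector $Z=(r-h,-2Vr)$. By Proposition \ref{prop_derivative}, $dh_\mu(\rho)$ is the inner product of $Z$ with $(\rho,I_\rho)$. So the slope is the norm of the orthogonal projection of $Z$ on $\Gamma$. Let $Z^\perp$ be the component of $Z$ orthogonal to $\Gamma$. Using \eqref{eq_variance}, we get
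\begin{equation}\label{eq_Pythagoras}
 |dh_\mu|_g^2=\|Z\|^2-\|Z^\perp\|^2=h_A^2-h^2+4\|Vr\|^2-\|Z^\perp\|^2.
\end{equation}
The following estimate is the main point of this article.

\begin{prop}\label{prop_distance}
For every Anosov metric, we have $\|Z^\perp\|\leqslant\|Vr\|$.
\end{prop}

\begin{proof}
Write $Z^\perp=(F,b)$, and set $\psi=(T^*)^{-1}b\in\cD$. The first components of $Z$ and of the elements of $\Gamma$ have zero mean, so $F$ has zero mean.

We first claim that $\pi_0\psi=0$. Let $\rho\in C^\infty(M)$ and $\xi_\rho=(T^*)^{-1}I_\rho$. Then $\xi_\rho$ is the unique element of $\cD$ such that
\[
 \la T^*\xi_\rho,T^*\eta\ra=\la H\rho,\eta\ra\qquad\text{for all }\eta\in\cD.
\]
By \eqref{eq_index_form}, the bilinear form on the left is invariant under the flip, while $(H\rho)\circ\iota=-H\rho$. Hence $\xi_\rho\circ\iota=-\xi_\rho$, and so $\pi_0\xi_\rho=0$. Now, since $Z-Z^\perp\in\Gamma$, there are smooth functions $\rho_j$ on $M$ such that $b=-2Vr-\lim_jI_{\rho_j}$ in $L^2$. By Lemmas \ref{lem_T} and \ref{lem_Y}, we have $\psi=-Y-\lim_j\xi_{\rho_j}$ in $L^2$, and $\pi_0Y=0$. This proves the claim.

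Next, $Z^\perp$ is orthogonal to $\Gamma$. So, for all $\rho\in C^\infty(M)$ of zero mean,
\[
 0=\la F,\rho\ra+\la T^*\psi,I_\rho\ra=\la F,\rho\ra+\la\psi,H\rho\ra.
\]
This also holds when $\rho$ is constant, because $F$ has zero mean. In other words,
\[
 \pi_0H\psi=\pi_0F
\]
in the sense of distributions. In particular, $\pi_0H\psi\in L^2$.

The smooth function $S_\delta\psi$ has zero average on each fiber, so we can write $S_\delta\psi=V\varphi_\delta$ with $\varphi_\delta\in C^\infty(SM)$. Set $f_\delta=X\varphi_\delta$. By Lemma \ref{lem_smoothing} and \eqref{eq_id_zero}, we have, as $\delta\to0$,
\[
 T^*V\varphi_\delta\to b\qquad\text{and}\qquad\pi_0f_\delta\to\pi_0F\qquad\text{in }L^2.
\]
Therefore, \eqref{eq_id_Pestov} and \eqref{eq_id_cross} give
\begin{equation}\label{eq_limits}
 N(f_\delta,f_\delta)\to\|\pi_0F\|^2+\|b\|^2\qquad\text{and}\qquad N(r,f_\delta)\to\la\pi_0r,\pi_0F\ra-2\la Vr,b\ra.
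\end{equation}

We can now conclude. Since $F$ has zero mean, the second limit in \eqref{eq_limits} shows that
\[
 \|Z^\perp\|^2=\la Z,Z^\perp\ra=\la r,F\ra-2\la Vr,b\ra=\lim_{\delta\to0}\left(\la r^\circ,F^\circ\ra+N(r,f_\delta)\right).
\]
As $N$ is nonnegative, the Cauchy--Schwarz inequality gives
\[
 \la r^\circ,F^\circ\ra+N(r,f_\delta)\leqslant\left(\|r^\circ\|^2+N(r,r)\right)^{\frac12}\left(\|F^\circ\|^2+N(f_\delta,f_\delta)\right)^{\frac12}.
\]
The first factor is equal to $\|Vr\|$, by the definition of $N$. By \eqref{eq_limits}, the second one tends to $(\|F\|^2+\|b\|^2)^{1/2}=\|Z^\perp\|$. Hence $\|Z^\perp\|^2\leqslant\|Vr\|\,\|Z^\perp\|$.
\end{proof}

Putting together \eqref{eq_Pythagoras} and Proposition \ref{prop_distance}, we obtain Theorem \ref{thmintro_slope}.

\begin{thm}\label{thm_slope}
Let $g$ be an Anosov metric on $M$ of total area $A$. Then
\[
 h_A^2-h_\mu(g)^2+3\|Vr\|^2\leqslant|dh_\mu|_g^2\leqslant h_A^2-h_\mu(g)^2+4\|Vr\|^2.
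\]
\end{thm}

\begin{cor}\label{cor_critical}
Let $g$ be an Anosov metric on $M$. The derivative of $h_\mu$ at $g$ vanishes along every area-preserving conformal deformation if and only if $g$ has constant curvature.
\end{cor}

\begin{proof}
If the derivative vanishes, then Theorem \ref{thm_slope} and \eqref{eq_variance} give $r\equiv h$. So $K\equiv-h^2$ by \eqref{eq_Riccati}. Conversely, if the curvature is constant, then $r$ is constant, and $dh_\mu=0$ by Proposition \ref{prop_derivative}.
\end{proof}

A conformal class contains exactly one metric of constant curvature and total area $A$, so this proves Theorem \ref{thmintro_critical}.

\begin{rem}
The norm \eqref{eq_norm} is modeled on Bonahon's intersection form on geodesic currents \cite{Bon}. Heuristically, the Lyapunov exponents define a signed current which represents the differential of the entropy, and whose self-intersection is the Godbillon--Vey invariant. Proposition \ref{prop_distance} then plays the role of a Hodge index theorem: the intersection form is nonpositive on the orthogonal complement of the conformal directions. This interpretation is not used in the proofs.
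\end{rem}

\section{Flexibility near metrics of non-constant curvature}\label{sec_flexibility}

In this section, $\sigma$ is a metric of constant curvature and total area $A$.

\begin{cor}\label{cor_flexible}
Let $g\in[\sigma]_A^{\An}$ be different from $\sigma$. There exists $\rho\in C^\infty(M)$ of zero mean such that
\[
 dh_\mu(\rho)>\left(h_A^2-h_\mu(g)^2\right)^{\frac12}\|\rho\|_g,\qquad\text{and so}\qquad d\Theta(\rho)<-\|\rho\|_g\leqslant-\|\rho\|.
\]
Let $g_t=c_te^{2t\rho}g$, where the constant $c_t$ is such that $g_t$ has total area $A$. Then, for every small $t_0>0$, the set $\{h_\mu(g_t)\mid|t|<t_0\}$ is a neighborhood of $h_\mu(g)$.
\end{cor}

\begin{proof}
Suppose that $Vr\equiv0$. Then $r$ is a function on $M$, so $Xr$ is odd under the flip, while $-r^2-K$ is even. By \eqref{eq_Riccati}, both vanish. So $r$ and $K$ are constant, which is excluded. Hence $\|Vr\|>0$, and $h<h_A$ by \eqref{eq_variance}. Theorem \ref{thm_slope} gives $|dh_\mu|_g^2>h_A^2-h^2$. The first claim follows, since $d\Theta=-(h_A^2-h^2)^{-1/2}\,dh_\mu$.

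By Proposition \ref{prop_derivative}, the function $t\mapsto h_\mu(g_t)$ is differentiable at every small $t$. Its derivative at $0$ is positive, which gives the second claim.
\end{proof}

In particular, $h_\mu$ has no local minimum in $[\sigma]_A^{\An}$, and $\sigma$ is its only local maximum. In negative curvature, we can combine this with the results recalled in the introduction.

\begin{cor}\label{cor_stability}
The function $h_\mu$ maps $[\sigma]_A^{<}\smallsetminus\{\sigma\}$ onto $(0,h_A)$, and its differential vanishes nowhere on that set. Moreover, every $g=e^{2u}\sigma\in[\sigma]_A^{<}$ satisfies
\[
 \int_M\left(e^u-m\right)^2\frac{dv_\sigma}{A}\leqslant\frac{|dh_\mu|_g^2}{h_A^2},\qquad\text{where }m=\int_Me^u\,\frac{dv_\sigma}{A}.
\]
\end{cor}

\begin{proof}
The metric $e^{2u}\sigma$ is negatively curved if and only if $\Delta_\sigma u>K_\sigma$. In that case, the metrics $e^{2tu}\sigma$, $t\in[0,1]$, are also negatively curved. After normalizing their area, they join $\sigma$ to $e^{2u}\sigma$ in $[\sigma]_A^{<}$, and $h_\mu$ is continuous along this path. By \cite{BE2}, the infimum of $h_\mu$ on $[\sigma]_A^{<}$ is $0$. So the first claim follows from \eqref{eq_variance} and Corollary \ref{cor_critical}.

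The left-hand side of the inequality is equal to $1-m^2$. This is at most $1-h^2/h_A^2$ by \eqref{eq_Katok}, and we conclude with Theorem \ref{thm_slope}.
\end{proof}

\section{Examples showing that the bounds are optimal}\label{sec_examples}

We now prove Theorem \ref{thmintro_sharp}. We will use the classical fact that, if $-\beta^2\leqslant K\leqslant-\alpha^2$ with $0<\alpha\leqslant\beta$, then $\alpha\leqslant r\leqslant\beta$.

\subsection{Metrics with almost constant curvature}

\begin{prop}\label{prop_sharp_three}
Suppose that $g$ has total area $A$ and that $-\beta^2\leqslant K\leqslant-\alpha^2$ with $0<\alpha\leqslant\beta$. Then
\[
 |dh_\mu|_g^2\leqslant h_A^2-h_\mu(g)^2+\left(4-\frac{\alpha^2}{\beta^2}\right)\|Vr\|^2.
\]
In particular, there is no conformal class in which the constant $3$ of Theorem \ref{thm_slope} can be increased.
\end{prop}

\begin{proof}
We may assume that $Vr\not\equiv0$. Consider $U=(Xr,T^*Vr)\in L^2\oplus L^2$. For $\rho\in C^\infty(M)$,
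\[
 \la Xr,\rho\ra+\la T^*Vr,I_\rho\ra=\la Xr,\rho\ra+\la Vr,H\rho\ra=-\la r,X\rho+VH\rho\ra=0.
\]
So $U$ is orthogonal to $\Gamma$. We apply \eqref{eq_Pestov} to $S_\delta r$ and let $\delta\to0$. Since $VX=XV+H$, $r\in C^1$ and $Vr\in\cD$, all the terms converge by Lemma \ref{lem_smoothing}. We obtain
\[
 \|U\|=\|VXr\|=2\|r\,Vr\|\leqslant2\beta\|Vr\|.
\]
On the other hand, $\la r-h,Xr\ra=0$ and $\la Vr,XVr\ra=0$, so
\[
 |\la Z^\perp,U\ra|=|\la Z,U\ra|=2\int r\,(Vr)^2\,d\mu\geqslant2\alpha\|Vr\|^2.
\]
Hence $\|Z^\perp\|\geqslant(\alpha/\beta)\|Vr\|$, and the inequality follows from \eqref{eq_Pythagoras}.

For the last claim, take metrics in $[\sigma]_A^{<}\smallsetminus\{\sigma\}$ that converge smoothly to $\sigma$. They have $\|Vr\|>0$, as in the proof of Corollary \ref{cor_flexible}, and we can let $\alpha/\beta$ tend to $1$.
\end{proof}

\subsection{Metrics with slowly varying curvature}

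\begin{prop}\label{prop_sharp_one}
For every $\delta>0$, there exists a metric $g$ on $M$, of total area $A$ and non-constant negative curvature, such that
\[
 |dh_\mu|_g^2\leqslant(1+\delta)\left(h_A^2-h_\mu(g)^2\right).
\]
\end{prop}

\begin{proof}
The inequality is invariant under scaling, so we can take $A=2\pi|\chi(M)|$. By pinching a separating closed geodesic, we get metrics $\sigma$ of curvature $-1$ on $M$ whose first positive Laplace eigenvalue $\lambda$ is arbitrarily small \cite{Bus}. Fix one with $\lambda\leqslant\min(1,\delta/200)$, and let $\eta\neq0$ satisfy $\Delta_\sigma\eta=-\lambda\eta$. Let $g=c_\eps e^{2\eps\eta}\sigma$, where $c_\eps=1+O(\eps^2)$ normalizes the area. Its curvature is
\[
 K=-1+\eps(\lambda+2)\eta+O(\eps^2)
\]
in the $C^1$ topology. Set $\kappa=K+1$, which has zero mean for $g$. Recall that $\|XK\|^2=\|HK\|^2$ is half of the mean of $|\mathrm{grad}\,K|^2$. So, for $\eps>0$ small enough, we have $\kappa\not\equiv0$,
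\[
 -4\leqslant K\leqslant-\frac14\qquad\text{and}\qquad\|XK\|=\|HK\|\leqslant\sqrt\lambda\,\|\kappa\|.
\]
In particular, $1/2\leqslant r\leqslant2$.

Taking the inner products of the two equations in \eqref{eq_Vr} with $Vr$ and $Er$, respectively, we get $\|Vr\|\leqslant2\|Er\|$ and $\|Er\|\leqslant\frac23\|HK\|$. Hence $\|Vr\|\leqslant\frac43\sqrt\lambda\,\|\kappa\|$. Moreover, by \eqref{eq_Riccati},
\[
 \|\kappa\|^2=-\la\kappa,Xr+r^2\ra=\la XK,r-h\ra-\la\kappa,r^2-h^2\ra\leqslant(\sqrt\lambda+4)\,\|\kappa\|\,\|r-h\|,
\]
so $\|\kappa\|\leqslant5\|r-h\|$. Therefore,
\[
 4\|Vr\|^2\leqslant200\lambda\,\|r-h\|^2\leqslant\delta\,(h_A^2-h^2),
\]
and the upper bound of Theorem \ref{thm_slope} gives the result.
\end{proof}

\end{document}
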